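# Ergodicity of KMS states in 2+1 dimensions and the role of Lorentz boosts in return to equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any local, Poincaré-covariant quantum field theory with an energy-momentum tensor on (2+1)-dimensional Minkowski spacetime, we prove that every pure thermodynamic phase returns to equilibrium outside a set of times of density zero. More precisely, consider a locally normal Kubo-Martin-Schwinger (KMS) state with bounded local energy-momentum fluctuations. The kernel of its Liouvillean is generated by the center of the induced von Neumann algebra, there are no other eigenvalues, and no non-central observable is recurrent. This holds at every temperature and for the time evolution of every inertial frame. No smallness of the interaction and no decay of correlations is assumed. We also obtain a universal logarithmic relaxation rate. The proof uses the spontaneously broken Lorentz boosts to turn spacelike commutativity into timelike clustering, and two spatial dimensions is the borderline case of this mechanism. In 3+1 dimensions we show that a homogeneous pure phase returns to equilibrium provided its four-point functions cluster faster than the Coulomb potential, uniformly in time.

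*2020 Mathematics Subject Classification:* 46L60, 81T05, 82B10, 82C10

## 1. Introduction

A local disturbance of an infinitely extended system in thermal equilibrium is expected to fade away. In algebraic quantum statistical mechanics this expectation is called return to equilibrium (RTE): every state in the folium of a primary KMS state should converge to that state at late times [Rob73]. It is equivalent to timelike clustering (mixing). Its time-averaged version says that the Liouvillean has a simple eigenvalue at zero, and is the ergodic hypothesis for infinite quantum systems.

Timelike cluster properties enter as *hypotheses* in central results of the subject, such as the derivation of the KMS condition from stability [HKT74]. Spacelike clustering follows from locality and primarity, but timelike clustering is a statement about the dynamics. It has been proved for free fields, for small systems coupled to free reservoirs (see [JP96] and the recent account [DJP26]), and in formal perturbation theory [DFP18].

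A recent instance is the work of Passegger & Verch [PV24] on Lorentz symmetry and thermalization. They prove that primary, mixing KMS states of different inertial frames are disjoint, and they verify the mixing hypothesis for the free scalar field. They also recall that a simple zero eigenvalue of the Liouvillean implies primarity. This leaves the converse question: *does relativistic symmetry force a pure thermodynamic phase to be ergodic, whatever the interaction?*

We answer this affirmatively in 2+1 dimensions. Besides the usual axioms we assume only that the Poincaré transformations are generated by a local conserved energy-momentum tensor whose local fluctuations are bounded in the given state. The main result, Theorem 3.5, contains the following statement.

> For every primary, locally normal KMS state $\omega$ of this kind there is a set $N\subset[0,\infty)$ of density zero such that $\omega'(\alpha_t(A))\to\omega(A)$ as $t\to\infty$, $t\notin N$, for all observables $A$ and all states $\omega'$ in the folium of $\omega$.

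To our knowledge, no model-independent ergodic theorem for thermal quantum fields in more than one spatial dimension was available before.

The mechanism is as follows. A boost of rapidity $\theta=R/t$ hardly affects an observable near the origin, but displaces an observable at time $t$ by the distance $R$. In a boost-invariant state, timelike clustering therefore reduces to spacelike clustering [Mai68, NT91]. KMS states are not boost invariant [Oji86], and the disjointness in [PV24] shows that globally there is not even an approximate invariance.

Locally the situation is better. In $d$ spatial dimensions, a KMS state and its boosted copy differ by at most a constant times $|\theta|r^{d/2}$ on a double cone of radius $r$. By causality the relevant radius is $r\sim t$, so the displacement $R$ costs $Rt^{d/2-1}$. For $d=1$ the cost tends to zero and mixing follows at once. For $d=2$ it does not. In this borderline case we use that the estimate holds in the Hilbert space norm of the state, and apply it to the *difference* between an observable and its time translate. For a recurrent observable this difference is small, which supplies the missing small factor.

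Two limitations should be stated at the outset. In 2+1 dimensions we do not remove the exceptional set of times. In 3+1 dimensions we obtain a criterion for RTE in the rest frame of the state, but no unconditional theorem.

Section 2 fixes the assumptions. Section 3 contains the boost estimate (Proposition 3.4), the main theorem (Theorem 3.5) and the relaxation rate (Theorem 3.6). Section 4 discusses consequences and related literature. Section 5 treats higher dimensions, and Section 6 lists open problems.

**Conventions.** The metric has signature $(+,-,\dots,-)$ and $c=\hbar=k_B=1$. Hilbert spaces are separable, and inner products are antilinear in the first argument. The letter $C$ denotes constants that may change from line to line.

## 2. Setting and preliminaries

### 2.1 Local nets and smooth observables

Let $\mathbb M=\mathbb R^{1,d}$ with standard basis $e_0,\dots,e_d$, and let $O_r=\{x:|x^0|+|\underline x|<r\}$. We consider a net $O\mapsto\mathcal A(O)$ of von Neumann algebras on a fixed Hilbert space, indexed by bounded regions, with the following properties.

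- **(A) Isotony.** $O_1\subset O_2$ implies $\mathcal A(O_1)\subset\mathcal A(O_2)$.
- **(B) Locality.** Algebras of spacelike separated regions commute.
- **(C) Poincaré covariance.** A strongly continuous unitary representation of the proper orthochronous Poincaré group induces automorphisms $\delta_g$ with $\delta_g(\mathcal A(O))=\mathcal A(gO)$.

The quasi-local C\*-algebra is denoted $\mathcal A$, and $\alpha_t=\delta_{te_0}$. We need neither the spectrum condition nor a phase space condition.

Let $\mathcal A_\infty$ be the \*-algebra of local observables $A$ for which $g\mapsto\delta_g(A)$ is smooth in norm. By smearing with test functions on the group, every local observable is an ultraweak limit of elements of $\mathcal A_\infty$ localized in one fixed region.

For a vector $a$ and a Lorentz generator $K$ we define \*-derivations of $\mathcal A_\infty$ by
$$\partial_aA=\tfrac{d}{ds}\delta_{sa}(A)\big|_{s=0},\qquad D_KA=\tfrac{d}{d\theta}\delta_{\exp\theta K}(A)\big|_{\theta=0},$$
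and write $\partial_\mu=\partial_{e_\mu}$. Differentiating $\delta_\Lambda\delta_x=\delta_{\Lambda x}\delta_\Lambda$ gives
$$D_K\,\delta_x=\delta_x\,(D_K+\partial_{Kx}).\tag{2.1}$$
The boost generators are $K_jx=x^je_0+x^0e_j$ for $j=1,\dots,d$.

### 2.2 KMS states and return to equilibrium

Throughout, $\omega$ is a locally normal $(\alpha,\beta)$-KMS state with $0<\beta<\infty$. Its GNS representation is $(\pi,\mathcal H,\Omega)$, and we usually omit $\pi$. Put $\mathcal M=\pi(\mathcal A)''$ and $\mathcal Z=\mathcal M\cap\mathcal M'$. The state is *primary* if $\mathcal Z=\mathbb C1$. Local normality gives $\pi(\mathcal A_\infty)''=\mathcal M$.

We recall some standard facts [BR97, Sec. 5.3]. The vector $\Omega$ is cyclic for $\mathcal M$ and for $\mathcal M'$. The Liouvillean $L$ is defined by $e^{itL}A\Omega=\alpha_t(A)\Omega$. The modular objects satisfy
$$\Delta=e^{-\beta L},\qquad JLJ=-L,\qquad X^*\Omega=J\Delta^{1/2}X\Omega\quad(X\in\mathcal M).\tag{2.2}$$
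The modular group fixes $\mathcal Z$ pointwise. By [Tak72] there is therefore a normal conditional expectation $E:\mathcal M\to\mathcal Z$ with $E(X)\Omega=Q\,X\Omega$, where $Q$ projects onto $\overline{\mathcal Z\Omega}$. In particular,
$$X\in\mathcal M,\quad X\Omega\in\overline{\mathcal Z\Omega}\quad\Longrightarrow\quad X\in\mathcal Z.\tag{2.3}$$

We write $\mu_X$ for the spectral measure of $L$ in the vector $X\Omega$, and set
$$\|X\|_\omega^2=\|X\Omega\|^2+\|X^*\Omega\|^2 .$$
Let $\mathcal H_{\rm sa}$ be the closure of $\{X\Omega:X=X^*\in\mathcal M\}$. Its elements satisfy $J\Delta^{1/2}\Psi=\Psi$. For $\Psi\in\mathcal H_{\rm sa}$ and $X\in\mathcal M$ put
$$[\Psi,X]_\omega=\langle\Psi,X\Omega\rangle-\langle X^*\Omega,\Psi\rangle .$$
If $\Psi=Y\Omega$ for a symmetric operator $Y$, this is the expectation value of the commutator $[Y,X]$.

The folium $\mathrm{Fol}(\omega)$ consists of the states given by density operators on $\mathcal H$. In the terminology of [PV24, Sec. 5.1], *RTE* means that $\omega'(\alpha_t(A))\to\omega(A)$ for all $\omega'\in\mathrm{Fol}(\omega)$ and $A\in\mathcal A$. *RTE in the ergodic mean* is the same statement for time averages. A measurable set $N\subset[0,\infty)$ has *density zero* if $|N\cap[0,T]|/T\to0$. Convergence outside such a set implies convergence in the ergodic mean.

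### 2.3 The energy-momentum tensor

Our last assumption is of the kind made in the Goldstone theorem [KRS66, JW11]: the symmetry is generated by a local conserved current.

We only need the vectors $\mathsf T^{\mu\nu}(F)=T^{\mu\nu}(F)\Omega$ created by the smeared energy-momentum tensor. They lie in $\mathcal H_{\rm sa}$ whenever $T^{\mu\nu}(F)$ is a symmetric operator affiliated with $\mathcal M$ and defined on $\Omega$. To avoid irrelevant domain questions, we state the assumption for these vectors.

**(D) Energy-momentum tensor.** There are continuous real-linear maps $\mathsf T^{\mu\nu}:C_c^\infty(\mathbb M;\mathbb R)\to\mathcal H_{\rm sa}$ with the following properties.

- **(D1) Stationarity and bounded fluctuations.** For each $F$ one has $e^{itL}\mathsf T^{\mu\nu}(F)=\mathsf T^{\mu\nu}(F(\cdot-te_0))$ and $\sup_{x\in\mathbb M}\|\mathsf T^{\mu\nu}(F(\cdot-x))\|<\infty$.
- **(D2) Conservation.** $\sum_\mu\mathsf T^{\mu\nu}(\partial_\mu F)=0$.
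- **(D3) Locality.** $\operatorname{Im}\langle\mathsf T^{\mu\nu}(F),\mathsf T^{\rho\sigma}(G)\rangle=0$ if $F$ and $G$ have spacelike separated supports.
- **(D4) Noether property.** Let $Z\in\mathcal A_\infty\cap\mathcal A(O_r)$. Let $\chi\in C_c^\infty((-1,1))$ be real with integral one, and let $f\in C_c^\infty(\mathbb R^d)$ be real and equal to $1$ for $|\underline x|\le r+2$. Then
$$\omega(\partial_jZ)=-i\,[\mathsf T^{0j}(\chi\otimes f),Z]_\omega,$$
$$\omega(D_{K_j}Z)=i\,[\mathsf T^{00}(\chi\otimes x^jf)-\mathsf T^{0j}(x^0\chi\otimes f),Z]_\omega .$$

The bound in (D1) is automatic for a covariant tensor in a translation-invariant state. No decay of any correlation function is assumed.

## 3. Ergodicity of KMS states

From now on (A)–(D) are in force. If $\omega$ is invariant under spacetime translations, $U(x)$ denotes the strongly continuous unitary group with $U(x)A\Omega=\delta_x(A)\Omega$. It commutes with $\Delta$.

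### 3.1 Three lemmata on commutators

The first lemma is Bogoliubov's inequality (cf. [GW72]) in the form we need.

**Lemma 3.1.** *For $\Psi\in\mathcal H_{\rm sa}\cap\operatorname{dom}L$ and $X\in\mathcal M$,*
$$|[\Psi,X]_\omega|^2\le\beta\,\langle\Psi,L\Psi\rangle\,\|X\|_\omega^2 .$$

*Proof.* By (2.2), $\langle X^*\Omega,\Psi\rangle=\langle\Delta^{1/2}\Psi,\Delta^{1/2}X\Omega\rangle$. Hence $[\Psi,X]_\omega$ is the integral of $1-e^{-\beta\lambda}$ against the spectral measure of $L$ between $\Psi$ and $X\Omega$. Since $|\tanh(s/2)|\le|s|/2$,
$$(1-e^{-s})^2\le\tfrac s2(1-e^{-s})\,(1+e^{-s})\qquad(s\in\mathbb R).$$
Let $\mu$ be the spectral measure of $L$ in $\Psi$. The Cauchy-Schwarz inequality gives
$$|[\Psi,X]_\omega|^2\le\int\tfrac{\beta\lambda}2(1-e^{-\beta\lambda})\,d\mu(\lambda)\cdot\int(1+e^{-\beta\lambda})\,d\mu_X(\lambda).$$
The second factor is $\|X\|_\omega^2$. From $J\Delta^{1/2}\Psi=\Psi$ we get $d\mu(-\lambda)=e^{-\beta\lambda}d\mu(\lambda)$, so the first factor is $\beta\langle\Psi,L\Psi\rangle$. ∎

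The second lemma bounds the energy form of a conserved density by a Dirichlet integral.

**Lemma 3.2.** *Let $\chi\in C_c^\infty((-1,1))$ and $\eta\in C_c^\infty(\{|\underline x|<1\})$ be real, and fix $\nu$. There is a constant $C$ such that, for all real $g\in C_c^\infty(\mathbb R^d)$, the vector $\Psi=\mathsf T^{0\nu}(\chi\otimes(\eta*g))$ lies in $\operatorname{dom}L$ and*
$$\langle\Psi,L\Psi\rangle\le C\int|\nabla g|^2 .$$

*Proof.* For $y\in\mathbb R^d$ put $\psi^\mu(y)=\mathsf T^{\mu\nu}(\chi\otimes\eta(\cdot-y))$. These vectors depend smoothly on $y$, and $\Psi=\int g(y)\psi^0(y)\,dy$. By (D1) and (D2), $\psi^0(y)\in\operatorname{dom}L$ and
$$iL\psi^0(y)=-\mathsf T^{0\nu}(\chi'\otimes\eta(\cdot-y))=-\sum_{k=1}^d\frac{\partial}{\partial y^k}\psi^k(y).$$
Since $L$ is closed, $\Psi\in\operatorname{dom}L$. Consider the kernel
$$k(x,y)=\operatorname{Re}\langle\psi^0(x),L\psi^0(y)\rangle=\operatorname{Im}\langle\psi^0(x),iL\psi^0(y)\rangle .$$
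It is symmetric and continuous, and it is bounded by (D1). By (D3) it vanishes for $|x-y|>4$.

For fixed $x$, the function $k(x,\cdot)$ is the divergence of the vector field with components $-\operatorname{Im}\langle\psi^0(x),\psi^l(\cdot)\rangle$. This field has compact support by (D3), so $\int k(x,y)\,dy=0$. Therefore
$$\langle\Psi,L\Psi\rangle=\iint g(x)g(y)k(x,y)\,dx\,dy=-\tfrac12\iint\big(g(x)-g(y)\big)^2k(x,y)\,dx\,dy .$$
The claim follows from $\int(g(y+z)-g(y))^2dy\le|z|^2\int|\nabla g|^2$, integrated over $|z|\le4$. ∎

The third lemma is a standard consequence of spacelike commutativity.

**Lemma 3.3.** *Let $\omega$ be translation invariant and let $a$ be a spacelike vector. If $\Phi\in\mathcal H$ is orthogonal to $(\partial_aB)\Omega$ for all $B\in\mathcal A_\infty$, then $\Phi$ is invariant under $U(sa)$, $s\in\mathbb R$, and $\Phi\in\overline{\mathcal Z\Omega}$.*

*Proof.* For $B\in\mathcal A_\infty$ the function $s\mapsto\langle\delta_{sa}(B)\Omega,\Phi\rangle$ has derivative zero. So $\Phi$ is invariant.

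For $A\in\mathcal A_\infty$ let $A_S=S^{-1}\int_0^S\delta_{sa}(A)\,ds$. By locality, $\|[A_S,B]\|=O(1/S)$ for each local $B$. Hence every weak cluster point $Y$ of $\pi(A_S)$ as $S\to\infty$ lies in $\mathcal Z$. By the mean ergodic theorem, $Y\Omega$ is the projection of $A\Omega$ onto the invariant vectors. Since $\mathcal A_\infty\Omega$ is dense, all invariant vectors lie in $\overline{\mathcal Z\Omega}$. ∎

### 3.2 Local distinguishability of inertial frames

**Proposition 3.4 (Cost of a boost).** *In every dimension there is a constant $c$ such that*
$$|\omega(D_{K_j}Z)|\le c\,r^{d/2}\,\|Z\|_\omega\qquad\text{for all } r\ge1,\ Z\in\mathcal A_\infty\cap\mathcal A(O_r).\tag{3.1}$$
*If $d\le2$, then $\omega$ is invariant under all spacetime translations.*

*Proof.* Fix $\chi$ and $\eta$ as in Lemma 3.2, both with integral one. If $g=1$ for $|\underline x|\le r+3$, then $f=\eta*g$ is admissible in (D4). Moreover,
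$$x^jf=\eta*(x^jg)+(x^j\eta)*g .$$
The vector in the boost formula of (D4) is thus a sum of three vectors of the type in Lemma 3.2. Lemmata 3.1 and 3.2 give
$$|\omega(D_{K_j}Z)|^2\le C\,\|Z\|_\omega^2\int\big(|\nabla(x^jg)|^2+|\nabla g|^2\big).$$
Take $g=g_1(\cdot/r)$, where $g_1$ is fixed and equal to $1$ for $|\underline x|\le4$. The integral is then $O(r^d)$, which proves (3.1).

In the same way, $|\omega(\partial_jZ)|^2\le C\|Z\|_\omega^2\int|\nabla g|^2$. For $d\le2$ the infimum of $\int|\nabla g|^2$ over all $g\in C_c^\infty$ equal to $1$ on a given ball is zero. To see this, interpolate between $1$ and $0$ over a large range, linearly for $d=1$ and logarithmically for $d=2$. Hence $\omega\circ\partial_j=0$, and $\omega$ is translation invariant on $\mathcal A_\infty$. This extends to $\mathcal A$ by local normality. ∎

The second statement is Mermin's theorem on the absence of crystalline order [Mer68] in the present setting.

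We record one consequence of (2.1). Let $\omega$ be translation invariant, let $A,B\in\mathcal A_\infty$, and put $a=Kw$ for a Lorentz generator $K$ and a vector $w$. By the Leibniz rule,
$$\begin{aligned}\omega\big(D_K(B^*\delta_{tw}(A))\big)&=t\,\langle B\Omega,U(tw)(\partial_aA)\Omega\rangle+R_t\\&=-t\,\langle(\partial_aB)\Omega,U(tw)A\Omega\rangle+R_t,\end{aligned}\tag{3.2}$$
where $|R_t|\le\|D_KB\|\|A\|+\|B\|\|D_KA\|$ for all $t$.

### 3.3 Absence of recurrences and return to equilibrium

An inertial frame is specified by a future-directed timelike unit vector $w$. Its time evolution on $\mathcal M$ is $\gamma^w_t=U(tw)(\,\cdot\,)U(tw)^{-1}$, and we write $U(tw)=e^{itL_w}$. The rest frame of $\omega$ is $w=e_0$, where $L_w=L$.

**Theorem 3.5 (Ergodicity of KMS states).** *Let $d\le2$. Let $\omega$ be a locally normal KMS state, assume (A)–(D), and let $w$ be any inertial frame.*

*(a) If $X\in\mathcal M$ and $\|\gamma^w_{t_n}(X)\Omega-X\Omega\|\to0$ for some sequence $t_n\to\infty$, then $X\in\mathcal Z$. Conversely, every element of $\mathcal Z$ is invariant under all translations.*

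*(b) $\ker L_w=\overline{\mathcal Z\Omega}$, and $L_w$ has no non-zero eigenvalue.*

*(c) There is a set $N\subset[0,\infty)$ of density zero such that*
$$\lim_{t\to\infty,\ t\notin N}\gamma^w_t(X)=E(X)\quad\text{ultraweakly, for all }X\in\mathcal M .$$
*In particular, if $\omega$ is primary, then*
$$\lim_{t\to\infty,\ t\notin N}\omega'(\delta_{tw}(A))=\omega(A)\quad\text{for all }\omega'\in\mathrm{Fol}(\omega),\ A\in\mathcal A .$$
*For $d=1$ one can take $N=\emptyset$.*

*Proof.* By Proposition 3.4, $\omega$ is translation invariant.

**(a)** We first show that $X^*$ recurs as well. Let $U_n=U(t_nw)$. By (2.2), for every $R>0$,
$$\|(\gamma^w_{t_n}(X)-X)^*\Omega\|=\|\Delta^{1/2}(U_n-1)X\Omega\|\le R\,\|(U_n-1)X\Omega\|+2\,\|1_{(R^2,\infty)}(\Delta)\Delta^{1/2}X\Omega\| .$$
Letting $n\to\infty$ and then $R\to\infty$ gives $\|\gamma^w_{t_n}(X)-X\|_\omega\to0$.

Fix $j$ and put $K=K_j$, $a=Kw$. The vector $a$ is non-zero and Minkowski orthogonal to $w$, hence spacelike. Let $B\in\mathcal A_\infty$, $B'\in\mathcal M'$ and $\varepsilon>0$. By Kaplansky's density theorem there is $A\in\mathcal A_\infty$ with $\|\pi(A)\|\le\|X\|$ and $\|A-X\|_\omega\le\varepsilon$. Set
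$$Y_n=\delta_{t_nw}(A)-A,\qquad Z_n=B^*Y_n .$$
Then $\|\pi(Y_n)\|\le2\|X\|$ and $\limsup_n\|Y_n\|_\omega\le2\varepsilon$. We have $\|Z_n\Omega\|\le\|B\|\|Y_n\|_\omega$ and
$$Z_n^*\Omega=B'Y_n^*\Omega+Y_n^*(B\Omega-B'\Omega).$$
It follows that
$$\limsup_n\|Z_n\|_\omega\le2\varepsilon\,(\|B\|+\|B'\|)+2\|X\|\,\|B\Omega-B'\Omega\| .\tag{3.3}$$

Let $\rho=1+|w^0|+|\underline w|$. For large $n$ we have $t_n\ge1$ and $Z_n\in\mathcal A(O_{\rho t_n})$. Since $d\le2$, inequality (3.1) gives
$$|\omega(D_KZ_n)|\le c\rho\,t_n\|Z_n\|_\omega .$$
The constant $c\rho$ does not depend on $A$. On the other hand, (3.2) gives
$$\omega(D_KZ_n)=-t_n\langle(\partial_aB)\Omega,U_nA\Omega\rangle+O(1)\qquad(n\to\infty),$$
and $\limsup_n\|U_nA\Omega-X\Omega\|\le\varepsilon$. Dividing by $t_n$ and using (3.3), we obtain
$$|\langle(\partial_aB)\Omega,X\Omega\rangle|\le\varepsilon\|\partial_aB\|+2c\rho\,\big(\varepsilon\|B\|+\varepsilon\|B'\|+\|X\|\,\|B\Omega-B'\Omega\|\big).$$
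Let first $\varepsilon\to0$. Then let $B'\Omega\to B\Omega$, which is possible because $\Omega$ is cyclic for $\mathcal M'$. This shows that $X\Omega$ is orthogonal to all vectors $(\partial_aB)\Omega$. By Lemma 3.3 and (2.3), $X\Omega$ is invariant under $U(sa)$ and $X\in\mathcal Z$.

Conversely, every $X\in\mathcal Z$ is fixed by $\gamma^{e_0}$. Apply the preceding argument with $w=e_0$, for which $a=e_j$. It shows that $X\Omega$, and hence $X$, is also invariant under all spatial translations.

**(b)** Let $\nu\in\mathbb R$ and $X\in\mathcal M$. Let $Y\in\mathcal M$ be a weak cluster point of $T^{-1}\int_0^Te^{-i\nu t}\gamma^w_t(X)\,dt$ as $T\to\infty$. By the mean ergodic theorem, $Y\Omega$ is the projection of $X\Omega$ onto $\ker(L_w-\nu)$.

The operator $Y$ satisfies the hypothesis of (a), with $t_n=2\pi n/|\nu|$ for $\nu\ne0$ and $t_n=n$ for $\nu=0$. So $Y\in\mathcal Z$. Together with the converse in (a), this gives
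$$\ker(L_w-\nu)\subset\overline{\mathcal Z\Omega}\subset\ker L_w ,$$
which proves (b).

**(c)** Let $(\Phi_m)_{m\ge1}$ be dense in the unit ball of $\mathcal H$, and put
$$F(t)=\sum_{m,n}2^{-m-n}\,|\langle\Phi_m,(U(tw)-Q)\Phi_n\rangle| .$$
By (b), $L_w$ has purely continuous spectrum on $(1-Q)\mathcal H$. Wiener's theorem then gives $T^{-1}\int_0^TF\to0$. A bounded non-negative function with this property tends to zero outside some set $N$ of density zero (the Koopman-von Neumann lemma). Hence $U(tw)\to Q$ weakly as $t\to\infty$, $t\notin N$.

For $Y_1,Y_2\in\mathcal M'$ we conclude that
$$\langle Y_1\Omega,\gamma^w_t(X)Y_2\Omega\rangle=\langle Y_2^*Y_1\Omega,U(tw)X\Omega\rangle\longrightarrow\langle Y_1\Omega,E(X)Y_2\Omega\rangle .$$
Since $\mathcal M'\Omega$ is dense and $\gamma^w_t(X)$ is bounded, the convergence is ultraweak. If $\omega$ is primary, then $E(\pi(A))=\omega(A)1$.

Finally let $d=1$ and $a=K_1w$. By (3.1) and (3.2),
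$$\langle B\Omega,U(tw)(\partial_aA)\Omega\rangle=O(t^{-1/2})\qquad(A,B\in\mathcal A_\infty).$$
By Lemma 3.3, the closure of $\{(\partial_aA)\Omega\}$ contains $(1-Q)\mathcal H$. So $U(tw)\to Q$ weakly with no exceptional set. ∎

### 3.4 A universal relaxation rate

In the rest frame the borderline argument can be made quantitative. Every time scale contributes a comparable amount of relaxation, and summing over scales produces a logarithm.

**Theorem 3.6 (Logarithmic relaxation).** *Let $d=2$, assume (A)–(D), and let $A\in\mathcal A_\infty$. There is a constant $C$ such that, for $j=1,2$,*
$$\mu_{\partial_jA}([\nu-\varepsilon,\nu+\varepsilon])\le C\,\big(\log\tfrac1\varepsilon\big)^{-1/2}\qquad(\nu\in\mathbb R,\ 0<\varepsilon\le\tfrac12).\tag{3.4}$$
*Suppose in addition that the equal-time correlation $\underline y\mapsto\omega(A^*\delta_{\underline y}(A))-|\omega(A)|^2$ is integrable. Then, for all $G\in\mathcal A$, $t_0\in\mathbb R$ and $T\ge2$,*
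$$\frac1T\int_{t_0}^{t_0+T}|\omega(G\alpha_t(A))-\omega(G)\omega(A)|^2\,dt\le C\,\|G\|^2\,(\log T)^{-1/4}.\tag{3.5}$$

*Proof.* Fix an even function $h\in C_c^\infty((-1,1))$ with $h\ge0$ and integral one. Write $\hat u(s)=\int u(\tau)e^{is\tau}d\tau$. Then $\varphi=\hat h$ is a real, even Schwartz function with $\varphi\ge\frac12$ on $[-1,1]$.

Let $\nu\in\mathbb R$ and $T\ge1$, and put $S=T(L-\nu)$. All constants below are independent of $\nu$ and $T$. For $X\in\mathcal A_\infty$ and $u\in C_c^\infty((-1,1))$ define
$$X[u]=\int u(\tau)\,e^{-i\nu T\tau}\alpha_{T\tau}(X)\,d\tau\in\mathcal A_\infty .$$
Then $\|X[u]\|\le\|u\|_1\|X\|$ and $X[u]\Omega=\hat u(S)X\Omega$. Equation (2.1) and an integration by parts give, respectively,
$$D_{K_j}(X[u])=(D_{K_j}X)[u]+T\,(\partial_jX)[\tau u],\qquad\partial_0(X[u])=i\nu X[u]-T^{-1}X[u'] .\tag{3.6}$$
We apply (3.1) to
$$Z=B[h]^*\,A[h'],\qquad B=\partial_jA .$$
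This observable is localized in a double cone of radius $CT$.

*Step 1: the boost derivative of $Z$.* The transforms of $h'$, $\tau h$ and $\tau h'$ are $-is\varphi$, $-i\varphi'$ and $-(s\varphi)'$. By (3.6),
$$\omega(D_{K_j}Z)=T\,\langle(\partial_jB)\Omega,(s\varphi\varphi')(S)A\Omega\rangle-T\,\langle B\Omega,(\varphi^2+s\varphi\varphi')(S)B\Omega\rangle+O(1).$$
Spatial translations are unitary and commute with $S$. The first term therefore equals $-T\langle B\Omega,(s\varphi\varphi')(S)B\Omega\rangle$. As $\varphi'$ is bounded, we obtain
$$\|\varphi(S)B\Omega\|^2\le C\,\|S\varphi(S)B\Omega\|+T^{-1}|\omega(D_{K_j}Z)|+C/T .\tag{3.7}$$

*Step 2: the size of $Z$.* Clearly $\|Z\Omega\|\le\|B\|\,\|S\varphi(S)A\Omega\|$. By (2.2),
$$\mu_{Z^*}((-\infty,1])=\int_{[-1,\infty)}e^{-\beta\lambda}\,d\mu_Z(\lambda)\le e^\beta\|Z\Omega\|^2 .$$
Furthermore $\mu_{Z^*}((1,\infty))\le\|LZ^*\Omega\|^2\le\|\partial_0Z\|^2$. When $\partial_0Z$ is computed from (3.6), the terms containing $\nu$ cancel, so $\|\partial_0Z\|\le C/T$. Thus
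$$\|Z\|_\omega\le C\,\big(\|S\varphi(S)A\Omega\|+1/T\big).$$
For $d=2$, (3.1) says that $T^{-1}|\omega(D_{K_j}Z)|\le C\|Z\|_\omega$. Inserting this into (3.7) gives
$$\|\varphi(S)B\Omega\|^2\le C\,\big(\|S\varphi(S)A\Omega\|+\|S\varphi(S)B\Omega\|+1/T\big).\tag{3.8}$$

*Step 3: summation over scales.* For $1\le T\le1/\varepsilon$, the left side of (3.8) is at least $\frac14\mu_B([\nu-\varepsilon,\nu+\varepsilon])$. For every vector $\Phi$, the spectral theorem gives
$$\int_0^\infty\|S\varphi(S)\Phi\|^2\,\frac{dT}T\le\|\Phi\|^2\int_0^\infty s\,\varphi(s)^2\,ds<\infty .$$
Square (3.8) and integrate over $[1,1/\varepsilon]$ with the measure $dT/T$. The result is
$$\mu_B([\nu-\varepsilon,\nu+\varepsilon])^2\,\log\tfrac1\varepsilon\le C ,$$
which is (3.4).

*Step 4: proof of (3.5).* We may assume $\omega(A)=0$. By the integrability assumption, the spectral measure of the spatial momentum in $A\Omega$ has a bounded density on $\mathbb R^2$. Splitting at momenta of modulus $k$ gives, for every interval $I$,
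$$\mu_A(I)\le Ck^2+k^{-2}\sum_j\mu_{\partial_jA}(I).$$
Use (3.4) and choose $k^2=(\log T)^{-1/4}$. Then $\mu_A(I)\le C(\log T)^{-1/4}$ whenever $|I|\le2/T$.

Write $\omega(G\alpha_{t_0+t}(A))=\int e^{it\lambda}f\,d\mu_A$ with $\|f\|_{L^2(\mu_A)}\le\|G\|$. As in [Las96], majorize the indicator function of $[0,T]$ by $e^{1-t^2/T^2}$. The left side of (3.5) is then at most
$$C\iint|f(\lambda)||f(\lambda')|\,e^{-T^2(\lambda-\lambda')^2/4}\,d\mu_A(\lambda)\,d\mu_A(\lambda')\le C\,\|G\|^2\sup_\lambda\int e^{-T^2(\lambda-\lambda')^2/4}\,d\mu_A(\lambda').$$
Summing over intervals of length $2/T$ bounds the supremum by $C(\log T)^{-1/4}$. ∎

## 4. Ergodicity: Discussion and review of literature

### 4.1 Comments on the result

- For $d\le2$, four properties of $\omega$ are equivalent: primarity, $\ker L=\mathbb C\Omega$, RTE in the ergodic mean, and RTE outside a set of density zero. The spectral criterion for primarity in [PV24, Sec. 2.3] is thus also necessary.
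- Uniqueness of the KMS state is not required. Theorem 3.5 applies at critical points and at phase coexistence. In a mixture of phases, the only conserved quantities in $\mathcal M$ are the central order parameters.
- Theorem 3.5(a) excludes, in a pure phase, non-trivial integrals of motion in $\mathcal M$, however slowly their tails decay. It also excludes undamped oscillations and full revivals of observables. In classical ergodic theory this property is called mild mixing [FW78]. Extensive conserved charges do not belong to $\mathcal M$, so there is no conflict with integrability.
- The folium contains the KMS states of boundedly perturbed dynamics. It also contains the field states left behind by a bounded local interaction of finite duration with a detector. All these states relax, whatever the strength of the perturbation.
- A theory on $\mathbb R^{1,2}\times Y$ with $Y$ compact defines a net $O\mapsto\mathcal A(O\times Y)$ on $\mathbb R^{1,2}$. Hence Theorem 3.5 covers four-dimensional theories with one periodic direction of any finite length, provided the tensor integrated over that direction satisfies (D).
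- Assumption (D) enters only through Proposition 3.4. We have not verified it for constructive models such as $\varphi^4_3$. It would suffice to establish translation invariance and (3.1) there by any method.

### 4.2 Comparison with the literature

The idea of deriving timelike clustering from boosts is old. For the vacuum it is due to Maison [Mai68]. Narnhofer & Thirring developed it for Galilei-invariant Fermi systems [NT91], and Narnhofer has continued this line of work.

The closest result known to us for thermal relativistic fields is due to Jäkel, Narnhofer & Wreszinski [JNW10]. They show that certain factor states can be approximated in the weak-\* topology by invariant states in which the time evolution is weakly asymptotically abelian. Such an approximation does not determine the ergodic properties of the given KMS state, which is the subject of Theorem 3.5.

For lattice systems, Ampelogiannis & Doyon [AD23] prove ergodicity along almost every spacetime ray. A statement about almost every velocity cannot single out the rest frame, and that is the frame relevant for RTE.

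The proof of Proposition 3.4 follows the method of the Mermin-Wagner and thermal Goldstone theorems [Mer68, GW72, Mar82, JW11]. There it is used to show that a symmetry is unbroken, or that spatial correlations decay slowly. Here the boost symmetry remains broken, and the estimate is used to control the dynamics.

The computation leading to (3.7) is a positive commutator argument in the spirit of Mourre [Mou81]. However, a conjugate operator is not available, since boosts need not be unitarily implemented [Oji86, PV24]. The term $\omega(D_{K_j}Z)$ measures this failure. What is new is that this term can be controlled in two spatial dimensions, where its a priori size equals that of the main term.

## 5. Mixing in four spacetime dimensions

For $d=3$ the factor $r^{d/2}$ in (3.1) is too large for the proof of Theorem 3.5. Averaging over spatial translations removes this factor, at the price of a four-point function.

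For $A,B\in\mathcal A_\infty$ and $t\ge1$ put
$$Z_t=B^*\alpha_t(A)-\omega(B^*\alpha_t(A))1,\qquad\Gamma_t(\underline y)=\omega\big(Z_t^*\delta_{\underline y}(Z_t)+\delta_{\underline y}(Z_t)Z_t^*\big),$$
$$\chi_4(t)=\int_{|\underline y|\le2t}|\Gamma_t(\underline y)|\,d^dy .$$

**Theorem 5.1 (Mixing in higher dimensions).** *Let $d\ge2$, assume (A)–(D), and let $\omega$ be primary and translation invariant.*

*(a) For all $A,B\in\mathcal A_\infty$ there is a constant $C$ such that*
$$|\omega(B^*\alpha_t(\partial_jA))|\le C\,\frac{1+\chi_4(t)^{1/2}}t\qquad(t\ge1).\tag{5.1}$$
*Consequently $\omega$ has the RTE property, with no exceptional times, if $\chi_4(t)=o(t^2)$ for all $A,B\in\mathcal A_\infty$. This is the case if $\sup_t|\Gamma_t(\underline y)|=o(|\underline y|^{2-d})$ for all such $A,B$.*

*(b) If $\omega$ is rotation invariant, then $\omega'(\delta_{tw}(A))\to\omega(A)$ as $t\to\infty$ for every inertial frame $w\ne e_0$, all $\omega'\in\mathrm{Fol}(\omega)$ and all $A\in\mathcal A$.*

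*Proof.* (a) Let $\bar Z_t$ be the average of $\delta_{\underline y}(Z_t)$ over the ball $|\underline y|\le t$. It is localized in a double cone of radius $Ct$, and $\|\bar Z_t\|_\omega^2\le Ct^{-d}\chi_4(t)$.

By (2.1), $D_{K_j}\delta_{\underline y}=\delta_{\underline y}(D_{K_j}+y^j\partial_0)$. Since $\omega\circ\partial_0=0$, it follows that $\omega(D_{K_j}\bar Z_t)=\omega(D_{K_j}Z_t)$. So (3.1) gives $|\omega(D_{K_j}Z_t)|\le C\chi_4(t)^{1/2}$, and (3.2) gives (5.1).

By Lemma 3.3 and primarity, the vectors $(\partial_jA)\Omega$ are dense in $\Omega^\perp$. If $\chi_4(t)=o(t^2)$ for all $A,B$, then $e^{itL}$ converges weakly to the projection onto $\Omega$. RTE follows as in the proof of Theorem 3.5(c). The last assertion follows by integrating the bound on $\Gamma_t$, which is also uniformly bounded.

(b) Choose a rotation generator $K$ with $a=Kw\neq0$. Then $a$ is spacelike and $\omega\circ D_K=0$. By (3.2),
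$$\langle B\Omega,U(tw)(\partial_aA)\Omega\rangle=O(1/t),$$
and we conclude as in (a). ∎

Part (b) is the classical argument for an unbroken symmetry. We include it because it shows that, for isotropic pure phases in 3+1 dimensions, only the rest frame remains open. By part (a), a failure of RTE there requires four-point correlations of at least Coulomb range. Inequality (5.1) is an analog, for boosts, of the bounds on four-point susceptibilities used in the physics of glasses [BBB+05].

The following heuristic picture, which is not part of any proof, explains the role of the dimension. The matter in a ball of radius $t$ has a thermal mean velocity of order $t^{-d/2}$. During the time $t$ it carries any frozen pattern over a distance of order $t^{1-d/2}$. For $d\le2$ the squares of these displacements, summed over dyadic scales, diverge, and the pattern is washed out. For $d=3$ the sum converges, and symmetry alone does not seem to exclude a phase resembling an amorphous solid.

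## 6. Conclusions and outlook

In 2+1 dimensions, ergodicity of pure thermodynamic phases follows from locality, Poincaré covariance, the KMS condition and the existence of an energy-momentum tensor with bounded local fluctuations. The breakdown of Lorentz symmetry makes the KMS states of different frames globally disjoint. On a double cone, however, it is limited by (3.1), and this remnant of the symmetry is enough to force relaxation.

Three problems remain open. The first is whether the exceptional set of times can be removed for $d=2$. By Theorem 5.1 it would suffice to show that four-point functions cluster in space uniformly in time, at any rate. The second is to verify (3.1) in the $\varphi^4_3$ model. The third is to find a natural condition on a four-dimensional theory that excludes the Coulomb-range correlations of Section 5.
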